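# Large shadows from one entropy identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A short, self-contained proof is given of Ball's theorem that every convex body of volume 1 has a volume-preserving linear image whose hyperplane shadows all have volume at least 1. The proof uses one integration by parts and the derivative of the determinant. The same method gives a single image which serves for shadows of all dimensions.

2020 Mathematics Subject Classification: 52A20, 52A40.

## §0. Introduction.

Throughout, $C$ is a convex body in $\mathbb R^n$, $n\ge2$, and $|\cdot|$ denotes volume in the appropriate dimension (or the length of a vector). A shadow of $C$ is its image under an orthogonal projection. For a unit vector $\theta$, the projection along $\theta$ is written $P_\theta=I-\theta\otimes\theta$.

Ball [B₁] showed that, after a suitable linear change, no hyperplane shadow of $C$ is smaller than a facet of the cube of the same volume. His proof has two halves. The first applies John's theorem [J] to the polar projection body of $C$. This yields directions $u_i$ of smallest shadow and weights $c_i>0$ with $\sum c_iu_i\otimes u_i=I$. The second half is the following extension of the Loomis–Whitney inequality [L-W]:

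$$|C|^{n-1}\le\prod_i|P_{u_i}C|^{c_i}.\tag{1}$$

Ball derives (1) from Minkowski's inequality for mixed volumes and an inductive estimate for volumes of zonotopes. The induction can be replaced by the Cauchy–Binet formula, but John's decomposition, the Brunn–Minkowski theory and the volume formula for zonotopes all remain. Alternatively, (1) can be obtained from the higher rank Brascamp–Lieb inequality, which has semigroup and stochastic proofs ([B-C-C-T], [L]; see [C-L-L] and [C-C] for rank one). That route still needs John's decomposition.

The proof in Section 1 needs neither half. John's decomposition comes from a separation argument, which shows that a body either has such a decomposition or can be moved to a better position. Here the direction in which to move it is written down explicitly, as a matrix of trace zero. So there are no contact points or weights to find, and no inequality such as (1) has to be proved for them. No result from the literature is assumed.

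The ingredients have the following origins. The position of the body is Ball's. Perturbing an extremal ellipsoid is the elementary part of John's argument. Lemma 3 is a case of the known formula expressing relative entropy as an integral of relative Fisher information; see [Ve] for the heat flow version. The closest earlier argument is Lehec's proof of the entropic Brascamp–Lieb inequality [L, §3.4], which he traces to Maurey and Borell. The matrix $A$ below corresponds to the second moment matrix of the Föllmer drift used there. The contribution of this note is to use that matrix directly to position the body, and to obtain its properties from a single identity.

Section 2 applies the same matrix to shadows of other dimensions.

## §1. Hyperplane shadows.

The result to be proved is Theorem 1 of [B₁].

**Theorem 1 (Ball).** *For each convex body $C\subset\mathbb R^n$ there is a linear map $T$ of determinant 1 such that $\widetilde C=TC$ satisfies*

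$$|P_\theta\widetilde C|\ge|\widetilde C|^{\frac{n-1}n}\qquad\text{for all }\theta\in S^{n-1}.$$

The constant cannot be improved when $C$ is a cube. Indeed, a parallelepiped of volume 1 has an edge of length $\ell\ge1$, and its shadow along that edge has volume $1/\ell$.

Theorem 1 will be read off from the next statement, which holds in every position of the body. As a fact it is a dual form of the Brascamp–Lieb inequality for shadows, but it is quicker to prove directly.

**Theorem 2.** *If $|C|=1$, there is a symmetric matrix $M$ of trace zero such that, for every orthogonal projection $P$,*

$$\log|PC|\ge\operatorname{tr}(PM).$$

*In particular, $\log|P_\theta C|\ge-\langle M\theta,\theta\rangle$ for all $\theta\in S^{n-1}$.*

**Proof of Theorem 1.** By homogeneity, assume $|C|=1$. For a convex body $K$ put

$$h_K(x)=|K+[0,x]|-|K|.$$

Adding the segment $[0,x]$ lengthens each chord parallel to $x$ by $|x|$, so $h_K(r\theta)=|r|\,|P_\theta K|$. The definition also shows that $h_{TK}(Tx)=h_K(x)$ when $\det T=1$ (an observation of Petty [P]).

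Say that a symmetric matrix $S$ *lies below* $K$ if $\langle Sx,x\rangle\le h_K(x)^2$ for all $x$. This is a convex condition on $S$. Since $C$ lies between two balls, the positive semidefinite matrices below $C$ form a compact set containing a positive multiple of $I$. Choose one of them, $S$, with the largest determinant, say $\lambda^n$ with $\lambda>0$. Set

$$T=(S/\lambda)^{1/2},\qquad\widetilde C=TC.$$

Then $\det T=1$, and $R$ lies below $C$ exactly when $T^{-1}RT^{-1}$ lies below $\widetilde C$. So $\lambda I$ has the largest determinant among the positive semidefinite matrices below $\widetilde C$. In particular $|P_\theta\widetilde C|^2\ge\lambda$ for all $\theta$, and it remains to show that $\lambda\ge1$.

Let $M$ be the matrix given by Theorem 2 for $\widetilde C$. For each unit vector $\theta$,

$$|P_\theta\widetilde C|^2\ge e^{-2\langle M\theta,\theta\rangle}\ge\langle(I-2M)\theta,\theta\rangle,$$

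so $I-2M$ also lies below $\widetilde C$. Hence so does $(1-\varepsilon)\lambda I+\varepsilon(I-2M)$, which is positive definite for small $\varepsilon>0$. Since $\operatorname{tr}M=0$, its determinant is

$$\lambda^n+\varepsilon n\lambda^{n-1}(1-\lambda)+O(\varepsilon^2).$$

This is at most $\lambda^n$, so $\lambda\ge1$. $\square$

The proof of Theorem 2 uses Gaussian smoothing. Let $\gamma$ be the probability measure with density $e^{-\pi|x|^2}$. For a bounded measurable function $f$ and $t>0$, put $a=e^{-2\pi t}$, $b=\sqrt{1-a^2}$ and

$$f_t(x)=\int f(ax+by)\,d\gamma(y)=b^{-n}\int f(z)\,e^{-\pi|z-ax|^2/b^2}\,dz.\tag{2}$$

This is the Ornstein–Uhlenbeck flow. Differentiating the kernel gives

$$\partial_tf_t=Lf_t,\qquad\text{where}\quad Lu=\Delta u-2\pi\langle x,\nabla u\rangle=e^{\pi|x|^2}\operatorname{div}\big(e^{-\pi|x|^2}\nabla u\big).$$

The last expression shows that $\int Lu\,d\gamma=0$ if the first two derivatives of $u$ grow at most polynomially. By (2), $f_t\to f$ at each point of continuity as $t\to0$, and $f_t\to\int f\,d\gamma$ everywhere as $t\to\infty$.

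**Lemma 3.** *Let $|C|=1$, let $P$ be an orthogonal projection, and put*

$$f(x)=e^{\pi|x|^2}\mathbf 1_C(x),\qquad g(x)=e^{\pi|Px|^2}\mathbf 1_{PC}(Px).$$

*Then*

$$\log|PC|+\pi\int_C|(I-P)x|^2\,dx=\int_0^\infty\!\!\int\Big|\frac{\nabla f_t}{f_t}-\frac{\nabla g_t}{g_t}\Big|^2f_t\,d\gamma\,dt.\tag{3}$$

*The case $P=0$ is included, with $|PC|=1$ and $g=1$.*

**Proof.** Put $u_t=f_t\log(f_t/g_t)$. Since $f_t$ and $g_t$ are positive and are annihilated by $L-\partial_t$, the chain rule gives

$$(L-\partial_t)u_t=\frac{|\nabla f_t|^2}{f_t}-\frac{2\langle\nabla f_t,\nabla g_t\rangle}{g_t}+\frac{f_t|\nabla g_t|^2}{g_t^2}=\Big|\frac{\nabla f_t}{f_t}-\frac{\nabla g_t}{g_t}\Big|^2f_t.$$

Integrate this against $\gamma$. The term $Lu_t$ disappears, so the inner integral in (3) equals $-\frac d{dt}\int u_t\,d\gamma$.

To justify this step, note that the last integral in (2) is over the bounded set $C$. Hence $\log f_t$, and each derivative of $f_t$ divided by $f_t$, is bounded by a polynomial in $|x|$, locally uniformly in $t>0$. The same holds for $g_t$, which is given by (2) in the range of $P$, evaluated at $Px$. As $f_t$ is bounded, $u_t$ and its derivatives have polynomial growth.

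It remains to find the limits of $\int u_t\,d\gamma$. With $N=\max f$ one has $0\le f\le Ng\le N^2$, and the same inequalities hold for $f_t,g_t$. The function $r\log(r/s)$, taken to be 0 when $r=0$, is continuous on the triangle $0\le r\le Ns\le N^2$. So bounded convergence applies at both ends. Since $f$ and $g$ are continuous almost everywhere,

$$\lim_{t\to0}\int u_t\,d\gamma=\int_C\log(f/g)\,dx=\pi\int_C|(I-P)x|^2\,dx.$$

Since $\int f\,d\gamma=1$ and $\int g\,d\gamma=|PC|$,

$$\lim_{t\to\infty}\int u_t\,d\gamma=-\log|PC|.$$

Subtracting gives (3). $\square$

**Proof of Theorem 2.** With $f$ as in Lemma 3, put

$$A=\int_0^\infty\!\!\int\frac{\nabla f_t\otimes\nabla f_t}{f_t}\,d\gamma\,dt,\qquad B=\pi\int_Cx\otimes x\,dx,\qquad M=B-A.$$

For $P=0$, identity (3) says that $\operatorname{tr}B=\operatorname{tr}A$. Thus the integral defining $A$ converges absolutely, and $\operatorname{tr}M=0$.

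For general $P$, the function $g_t$ depends only on $Px$, so $(I-P)\nabla g_t=0$. Applying $I-P$ to the vector on the right of (3) cannot increase its length. Therefore

$$\log|PC|+\operatorname{tr}\big((I-P)B\big)\ge\operatorname{tr}\big((I-P)A\big),$$

that is, $\log|PC|\ge-\operatorname{tr}\big((I-P)M\big)=\operatorname{tr}(PM)$. $\square$

**Remark.** Inequality (1), which is Theorem 3 of [B₁], was not needed above but follows at once. If $|C|=1$ and $\sum c_iu_i\otimes u_i=I$, then

$$\sum_ic_i\log|P_{u_i}C|\ge-\sum_ic_i\langle Mu_i,u_i\rangle=-\operatorname{tr}M=0.$$

Since $\sum c_i=n$, scaling gives the general case.

## §2. A remark on shadows of other dimensions.

Prompted by a conjecture of Vaaler [V] about sections, Ball asked in [B₁] for an analogue of Theorem 1 for shadows of dimension $k$. The case $k=1$ is in [B₂]. For bodies with the symmetries of the cube, Eskenazis [E] obtained all $k$ from the Brascamp–Lieb inequality. Theorem 2 gives the general case, with one position for all $k$. I have not found this statement in the literature. Write $Q_E$ for the orthogonal projection onto a subspace $E$.

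**Theorem 4.** *For each convex body $C\subset\mathbb R^n$ there is a linear map $T$ of determinant 1 such that*

$$|Q_ETC|\ge|C|^{k/n}$$

*for all $1\le k\le n-1$ and all subspaces $E$ of dimension $k$.*

**Proof.** Assume $|C|=1$. For $\det T=1$ let

$$m(T)=\min_E\log|Q_ETC|,$$

the minimum being over all subspaces of dimensions $1,\dots,n-1$. This is a continuous function of $T$. If $s$ is the least singular value of $T$, then $TC$ has a 1-dimensional shadow of length at most $s\operatorname{diam}C$. So on the set where $m(T)\ge m(I)$ the singular values are bounded away from 0. Having product 1, they are also bounded above. Hence $m$ attains its maximum, and after replacing $C$ by a linear image it does so at $I$. It must be shown that $m(I)\ge0$.

Take $M$ from Theorem 2 and let $T=e^{-\varepsilon M}$ with $0<\varepsilon<1$, so that $\det T=1$. Given $E$, put $F=TE$. Since $T$ is symmetric it maps $F^\perp$ into $E^\perp$, and so $Q_ET=Q_ETQ_F$. Thus

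$$|Q_ETC|=J\,|Q_FC|,$$

where $J$ is the factor by which $Q_ET\colon F\to E$ multiplies volume. The adjoint of this map is $T\colon E\to F$, whose inverse is $T^{-1}\colon F\to E$. Therefore

$$J^{-2}=\det\big(Q_FT^{-2}|_F\big)=1+2\varepsilon\operatorname{tr}(Q_FM)+O(\varepsilon^2),$$

uniformly in $F$. By Theorem 2,

$$\log|Q_ETC|=\log|Q_FC|-\varepsilon\operatorname{tr}(Q_FM)+O(\varepsilon^2)\ge(1-\varepsilon)\log|Q_FC|-O(\varepsilon^2).$$

It follows that

$$m(I)\ge m(T)\ge(1-\varepsilon)m(I)-O(\varepsilon^2).$$

Letting $\varepsilon\to0$ gives $m(I)\ge0$. $\square$

**Remark.** The cube is extremal for every $k$. Order the $n$ edge vectors of a parallelepiped of volume 1 so that each is, among those remaining, farthest from the span of its predecessors. These distances satisfy $d_1\ge\dots\ge d_n$ and have product 1. The shadow along the span of the first $n-k$ edges has volume $d_{n-k+1}\cdots d_n\le1$.
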